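# Overhanging internal gravity waves: periodic waves, solitary waves and bores

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that steady overhanging gravity waves exist on the interface between two irrotational fluids, without surface tension. Such waves were computed by Meiron and Saffman in 1983. Periodic ones exist for all densities, all layer depths (finite or infinite) and all wavelengths. On the branch bifurcating from the flat interface, every wave outside a compact set overhangs, and the arc–chord constant is unbounded. For every density ratio we also obtain overhanging bores and, when the upper layer is deep enough, overhanging solitary waves. The main step is an a priori estimate showing that the interface cannot become singular while its arc–chord constant stays bounded.

## 1. Introduction

Layered fluids are the standard model of stratified water. Chen and Walsh [6] justified the layered approximation for small steady waves and proposed it as a route to their qualitative theory. Their work, like most of the subject, assumes that all streamlines are graphs. Computations have long indicated that large internal waves leave this class: the interface stays smooth, passes the vertical, and carries heavy fluid above light fluid. We prove this for the classical two-layer model.

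### 1.1. The problem

Two fluids of densities $\rho_->\rho_+>0$ fill the channel $-h_-<y<h_+$, where $h_\pm\in(0,\infty]$. They occupy the regions $\Omega_-$ below and $\Omega_+$ above a smooth embedded curve $\Gamma$. A steady wave is described by a function $\psi$ satisfying

$$
\begin{aligned}
&\Delta\psi=0\ \text{ in }\Omega_\pm,\qquad \psi=0\ \text{ on }\Gamma,\\
&\psi=a_\pm y\ \text{ on } y=\pm h_\pm\qquad(\psi-a_\pm y\text{ bounded in }\Omega_\pm\text{ if }h_\pm=\infty),\\
&q_-^2-q_+^2=b(y):=b_0-2\gamma y\ \text{ on }\Gamma .
\end{aligned}\tag{1}
$$

Here $q_\pm$ are the traces of $q=|\nabla\psi|$ from $\Omega_\pm$, and $\gamma,b_0$ are unknown constants.

For a wave of speed $c$, the function $\psi$ is $\sqrt{\rho_\pm}/c$ times the stream function in the moving frame, and
$$a_\pm=\sqrt{\rho_\pm},\qquad \gamma=g(\rho_--\rho_+)/c^2 .$$
Other values $a_\pm>0$ describe layers in relative motion, and $a_+=a_-$ is the Boussinesq limit.

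Write $z=x+iy$ and parametrize $\Gamma$ by arclength from left to right, with $z'(s)=e^{i\theta(s)}$. Put
$$\Theta=\sup|\theta|,\qquad K(\Gamma)=\sup_{s\ne s'}\frac{|s-s'|}{|z(s)-z(s')|}.$$
The wave **overhangs** if $\Theta>\pi/2$. We call $K(\Gamma)$ the arc–chord constant.

A **symmetric wave** of period $2L$ is a solution of (1) for which $\theta$ is odd and $2\ell$-periodic, $x(0)=0$, $z(s+2\ell)=z(s)+2L$, and $\int y\,dx=0$ over a period. Thus $h_\pm$ are the mean depths. When $a_\pm=\sqrt{\rho_\pm}$, the second line of (1) says that, in the laboratory frame, a finite layer carries no net flux and an infinite layer is at rest at infinity.

A symmetric wave is **regular** if $0<\theta<\pi$ on $(-\ell,0)$. It then rises from a trough $z_t=-L+iy_t$ to a crest $z_c=iy_c$, with $y_t<0<y_c$. Its height is $A=y_c-y_t$.

### 1.2. Previous results

Holyer [12] followed periodic waves numerically up to a vertical tangent, and Meiron and Saffman [16] computed overhanging ones; see also [15]. Overhanging solitary waves and bores were computed in [17] and [10]. Chen, Walsh and Wheeler [8] describe the rigorous confirmation of such computations as "among the largest open problems in water waves".

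The best rigorous results for (1) are the following.

- Amick and Turner [4] constructed a global branch of solitary waves. It either approaches a bore or develops a vertical tangent in the limit.
- Sun [20] constructed a global branch of periodic waves between two infinitely deep fluids. The alternatives at its end do not force overhanging.
- Chen, Walsh and Wheeler [7, 8] constructed global branches of bores and proved that the slope tends to infinity along the elevation branch. All their interfaces are graphs. They note that their theorem does not produce an overhanging bore.

The known constructions of overhanging steady waves rely on surface tension [1] or on vorticity [13, 9, 5]. They either perturb from zero gravity or, in the case of Cadiot and Haziot [5], are computer-assisted at fixed parameters. The global theory for interfaces in [2] allows overhanging but requires surface tension. To our knowledge, no overhanging solution of (1) had been proved to exist.

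### 1.3. New results

For $n\ge1$ let $k_n=n\pi/L$ and
$$\gamma_n=k_n\,(a_-^2\coth k_nh_-+a_+^2\coth k_nh_+).$$
We topologize symmetric waves by $(\theta,\gamma)\in C^{1,1/2}\times\mathbb R$, after rescaling the period of $\theta$ to $2\pi$.

**Theorem 1 (periodic waves).** *Let $a_\pm>0$, $h_\pm\in(0,\infty]$ and $L>0$ be arbitrary. There is a connected set $\mathcal C$, consisting of the flat solution with $\gamma=\gamma_1$ and of regular waves with $\gamma>0$, with the following properties.*

1. *On $\mathcal C$ the height is bounded and the interface stays away from the walls, but $K(\Gamma)$ is unbounded. Each subset $\{K(\Gamma)\le K\}$ is compact.*
2. *For some $\delta>0$ the subset $\{\Theta\le\pi/2+\delta\}$ is compact.*

*In particular, every wave outside a compact proper subset of $\mathcal C$ overhangs, and $\Theta$ takes every value in $(0,\pi/2+\delta]$.*

**Theorem 2 (solitary waves).** *Let $a_\pm=\sqrt{\rho_\pm}$ with $\rho_->\rho_+>0$. There is $R$, depending only on $\rho_-/\rho_+$, such that the following holds whenever $h_-<\infty$ and $Rh_-\le h_+\le\infty$. For some $\delta>0$ and every $\Theta_0\in(0,\pi/2+\delta]$, problem (1) has a smooth solution with $\gamma>0$ and $\Theta=\Theta_0$ that is a solitary wave of elevation. That is, $\Gamma$ is symmetric, descends monotonically from its crest to $y=0$ on both sides, and $\nabla\psi\to(0,a_\pm)$ at infinity.*

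**Theorem 3 (bores).** *Let $a_\pm=\sqrt{\rho_\pm}$ with $\rho_->\rho_+>0$, and let $0<H<\infty$. For some $\delta>0$ and every $\Theta_0\in(0,\pi/2+\delta]$, there are depths with $h_-+h_+=H$ and a smooth solution of (1) with $\gamma>0$ and $\Theta=\Theta_0$ that is a bore. That is, $y\to0$ on $\Gamma$ and $\nabla\psi\to(0,a_\pm)$ as $x\to-\infty$, and $\Gamma$ rises monotonically to the height*
$$D=\frac{H\sqrt{\rho_-}}{\sqrt{\rho_-}+\sqrt{\rho_+}}$$
*above the bed as $x\to+\infty$.*

Unboundedness of $K(\Gamma)$ is a weak form of the self-contact seen numerically in [15]. We do not identify the limiting shape. Nor do we prove that our solitary waves and bores lie on the branches of [4, 7].

### 1.4. Method

The flow angle is continuous across $\Gamma$ and solves
$$-\operatorname{div}(q^2\nabla\theta)=\gamma\sin\theta\,ds|_\Gamma .$$
This equation does not distinguish a vertical tangent. Its difficulty is that the weight $q^2$ might degenerate in both fluids at one point.

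A Dirichlet growth argument in the style of Morrey gives a Hölder estimate for the velocity that needs no lower bound on $q$. We then exclude double stagnation, using that $\theta$ is a bounded supersolution between trough and crest. For uniformly Lipschitz monotone graphs, double stagnation was excluded in [8] by monotonicity formulas, and our use of the critical rate $r^{3/2}$ is in the spirit of that paper. Our estimates are uniform in the period, so solitary waves and bores follow from a long-wave limit, a device used in [3].

## 2. The flow angle

Consider a symmetric wave, and let $S$ be the part of the open channel with $-L<x<0$. If $x(s)=0$, then $z(s)=z(-s)$, so $s=0$. Likewise each line $x\in L\mathbb Z$ meets $\Gamma$ exactly once. Hence $\Gamma\cap S$ is the arc $-\ell<s<0$.

Each quotient $\Omega_\pm/2L\mathbb Z$ is conformally an annulus or a punctured disc, on which $\psi$ is a multiple of $\log|w|$. So the holomorphic function $W=\psi_y+i\psi_x$ has no zeros in $\overline{\Omega_\pm}$. Write
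$$W=qe^{-i\theta},$$
with $\theta=0$ on a wall, and $\theta\to0$ exponentially in an infinite layer. By symmetry $\theta=0$ on the lines $x\in L\mathbb Z$. On $\Gamma$ we have $\nabla\psi=q_\pm\nu$, where $\nu=iz'$. Therefore both traces of the harmonic function $\theta$ equal the inclination of $\Gamma$.

The Cauchy–Riemann equations read $(\log q)_x=-\theta_y$ and $(\log q)_y=\theta_x$. They give
$$|W'|=q|\nabla\theta|,\qquad df\wedge d(q^2/2)=q^2\nabla\theta\cdot\nabla f\;dx\wedge dy .$$
Along $\Gamma$ we have $d(q_+^2-q_-^2)/2=\gamma\sin\theta\,ds$. Green's theorem in each fluid thus yields
$$
\int_U q^2\nabla\theta\cdot\nabla f=\int_{\partial U\setminus\Gamma}f\,q\,dq+\gamma\int_{\Gamma\cap U}f\sin\theta\,ds. \tag{2}
$$
This holds if $U\cap\Omega_\pm$ are Jordan domains with rectifiable boundaries, and $f$ is continuous and smooth on each side. It also holds, without the boundary term, for every Lipschitz $f$ with compact support in the channel. Its pointwise form on $\Gamma$ is
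$$
q_-^2\,\partial_\nu\theta_--q_+^2\,\partial_\nu\theta_+=\gamma\sin\theta. \tag{3}
$$

*Until the end of Section 4 all waves are regular.* The maximum principle then gives $0<\theta<\pi$ in $S$, and $|\theta|<\pi$ everywhere. Since $\theta_x\le0$ on $x=0$, the speed $q$ is nonincreasing in $y$ on the vertical line above the crest.

The half-turn $z\mapsto-L-z$, $\psi\mapsto-\psi$ exchanges the two layers, and crests with troughs. So each statement about crests has a counterpart for troughs.

We need four consequences of (2).

*Energy identity.* Taking $f=\theta$ on $S$ gives
$$
\int_S|W'|^2=\gamma\int_{\Gamma\cap S}\theta\,dy .\quad\text{Hence }\gamma>0\text{ and }\int_S|W'|^2\le\pi\gamma A. \tag{4}
$$

*Caccioppoli inequality.* For a Lipschitz cutoff $\phi$, taking $f=\theta\phi^2$ gives
$$
\int|W'|^2\phi^2\le4\pi^2\int q^2|\nabla\phi|^2+2\pi\gamma\int_\Gamma\phi^2\,ds. \tag{5}
$$

*Logarithmic estimate.* Suppose $\phi$ has compact support in $S$, and $v=\theta-t>0$ on this support for a constant $t$. Moser's test function $f=\phi^2/v$ gives
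$$
\int q^2|\phi\nabla\log v-\nabla\phi|^2+\gamma\int_\Gamma\phi^2\,\frac{\sin\theta}{v}\,ds=\int q^2|\nabla\phi|^2. \tag{6}
$$
Take $t=0$ and use $\sin\theta\ge\theta\cos\theta$ on $(0,\pi)$. This gives
$$
\gamma\int_\Gamma\phi^2\,dx\le\int q^2|\nabla\phi|^2. \tag{7}
$$

*Minimum principle.* If $U\Subset S$ is open, then
$$
\min_{\overline U}\theta=\min_{\partial U}\theta. \tag{8}
$$
Indeed, take $f=(\min_{\partial U}\theta-\theta)_+\mathbf 1_U$. The left side of (2) is $-\int q^2|\nabla f|^2$ and the right side is nonnegative, so $f=0$.

## 3. Global bounds

Let $u_\pm=|\psi|\mathbf 1_{\Omega_\pm}$. These functions are subharmonic in the channel, with $\Delta u_\pm=q_\pm\,ds|_\Gamma$. If $z\in\Gamma$ and the disc $B(z,2r)$ lies in the channel, then $\Gamma\cap B(z,r)$ has length at least $2r$. Testing against a cutoff therefore gives
$$
\text{mean of }q_\pm\text{ over }\Gamma\cap B(z,r)\ \le\ \frac{C}{r}\sup_{B(z,2r)}u_\pm , \tag{9}
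$$
with an absolute constant $C$.

A flat flow with interface $y=d$ has speeds $\sigma_\pm(d)=a_\pm h_\pm/(h_\pm\mp d)$, read as $a_\pm$ if $h_\pm=\infty$. Define
$$G(d)=\sigma_-(d)^2-\sigma_+(d)^2-b(d).$$
The maximum principle gives
$$
\begin{aligned}
\sigma_+(y_c)(y-y_c)&\le u_+\le\sigma_+(y_t)(y-y_t)_+,\\
\sigma_-(y_t)(y_t-y)&\le u_-\le\sigma_-(y_c)(y_c-y)_+ .
\end{aligned}\tag{10}
$$
Differentiating at the crest and trough, we obtain
$$
\begin{aligned}
&q_+(z_c)\ge\sigma_+(y_c)\ge a_+,&&q_-(z_c)\le\sigma_-(y_c)\le a_-,\\
&q_-(z_t)\ge\sigma_-(y_t)\ge a_-,&&q_+(z_t)\le\sigma_+(y_t)\le a_+ .
\end{aligned}\tag{11}
$$
In particular,
$$
G(y_t)\le0\le G(y_c). \tag{12}
$$

**Lemma 4.** *Every regular wave satisfies the following bounds.*

*(a) $|b|\le C(a_++a_-)^2$ on $\Gamma$, with $C$ absolute.*

*(b) $A\le CL$, with $C$ depending only on $a_-/a_+$.*

*(c) If $a_->a_+$, then $A\le C_*h_-$, with $C_*$ depending only on $a_-/a_+$.*

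*Proof.* (a) Let $\bar u$ be the supremum of $u_++u_-$ in the band $0.3A\le y-y_t\le0.7A$. Apply (9) with $r=A/20$ at points of $\Gamma$ of heights $y_t+0.4A$ and $y_t+0.6A$. This gives two points of $\Gamma$, with heights at least $A/10$ apart, at which $|b|\le(q_++q_-)^2\le C(\bar u/A)^2$. Since $b$ is affine,
$$\max_\Gamma|b|\le C(\bar u/A)^2.$$
By (10), $\bar u\le(a_++a_-)A$.

(b) Let $k=\pi/(3L)$. The function $u_-$ vanishes on the top and sides of the rectangle $|x|<L$, $y_t<y<y_c$, and is at most $a_-A$ on the bottom. Hence, in this rectangle,
$$u_-\le2a_-A\cos(kx)\,\frac{\sinh k(y_c-y)}{\sinh kA}.$$
Together with its counterpart for $u_+$, this gives $\bar u\le2(a_++a_-)Ae^{-0.3kA}$. It also gives $q_-(z_c)\le2a_-kA/\sinh kA$. Therefore
$$a_+^2\le q_+(z_c)^2\le q_-(z_c)^2+\max_\Gamma|b|\le C(a_++a_-)^2e^{-0.6kA},$$
which bounds $kA$.

(c) By (11), $b(y_t)\ge\beta:=a_-^2-a_+^2>0$. By (a), $b\ge\beta/2$ on $[y_t,y_t+4\kappa A]$ for some $\kappa\in(0,1/4]$ depending only on $a_-/a_+$. At these heights $q_-^2\ge\beta/2$. Apply (9) at height $y_t+2\kappa A$ with $r=\kappa A$, and use $u_-\le a_-h_-$. We get $\sqrt{\beta/2}\le Ca_-h_-/(\kappa A)$. ∎

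Call a regular wave **$M$-admissible** if
$$M^{-1}\le a_\pm\le M,\qquad h_\pm\ge M^{-1},\qquad L\ge M^{-1},\qquad A\le M .$$
For fixed $a_\pm,h_\pm,L$, Lemma 4(b) shows that all regular waves are $M$-admissible for a single $M$. The definition places no upper bound on $L$. In the rest of this section, $c$ and $C$ denote positive constants depending only on $M$.

**Lemma 5.** *There is $r_0\in(0,1/M]$, depending only on $M$, such that the interface of every $M$-admissible wave is at distance at least $3r_0$ from the walls. Moreover $\gamma\le C$, and*
$$
a_+t\le u_+(z_c+it)\le Ct\quad(0\le t\le r_0), \tag{13}
$$
$$
\int_{B(z,r_0)}q^2\le C\quad(y_t-r_0\le\operatorname{Im}z\le y_c+r_0). \tag{14}
$$

*Proof.* By (11) and Lemma 4(a),
$$\sigma_+(y_c)^2\le q_+(z_c)^2\le a_-^2+\max_\Gamma|b|\le C .$$
This bounds $h_+-y_c$ from below, and the lower wall is treated in the same way. The lower bound in (13) follows from (10). The upper bound holds because $q\le q_+(z_c)$ above the crest. Estimate (14) follows from (10) and the usual Caccioppoli inequality for the nonnegative subharmonic functions $u_\pm$.

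Finally, take $\phi=\phi_1(x)\phi_2(y)$ in (7). Here $\phi_1$ is a fixed bump function in $(-1/M,0)$, and $\phi_2$ equals $1$ on $[y_t,y_c]$ and falls linearly to $0$ within distance $r_0$. Then $\int_\Gamma\phi^2dx=\int_{\mathbb R}\phi_1^2$, and (14) gives $\gamma\le C$. ∎

We use the following fact twice. Let $u>0$ be harmonic in a sector of opening $\omega$ and radius $R$. Let $u[t]$ be its value on the bisector at distance $t$ from the vertex. Mapping to a half-disc and applying Harnack's inequality gives
$$
u[t]\ge c_\omega\,(t/R)^{\pi/\omega}\,u[R/2]\qquad(0<t\le R/2). \tag{15}
$$

**Lemma 6.** *There are $\delta\in(0,\pi/6]$ and $K$, depending only on $M$, such that every $M$-admissible wave with $\Theta\le\pi/2+\delta$ has $K(\Gamma)\le K$.*

*Proof.* Take $x_1+iy_1\in\Gamma\cap S$, and put
$$t=y_c-y_1,\qquad w=|x_1|+t\tan\delta,\qquad r=\min(t,r_0).$$
On $\Gamma\cap S$ we have $dx/dy=\cot\theta\ge-\tan\delta$. So $|x|\le w$ on the arc from this point to the crest. By symmetry, $\Gamma\cap B(z_c,r)$ lies in the half-strip $\{|x|\le w,\ y\le y_c\}$.

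Suppose $w\le r/8$. Then $\Omega_+$ contains the sector with vertex $z_c+iw$, opening $3\pi/2$, radius $r/2$ and bisector pointing upward. By (13) and (15),
$$Cw\ge u_+(z_c+2iw)\ge c\,(w/r)^{2/3}\,r .$$
Thus $w\ge cr$, and this is trivially true if $w>r/8$. Since $t\le M$, we get $w\ge c_1t$, with $c_1>0$ depending only on $M$.

Choose $\delta\le\pi/6$ with $\tan\delta\le c_1/2$. Then $y_c-y_1\le C|x_1|$. Likewise $y_1-y_t\le C|x_1+L|$.

Between a trough and a crest the tangent stays within $\pi/3$ of a fixed direction, so arclength is at most twice the chord. Any other arc can be cut at crests and troughs into pieces that each have an endpoint at a crest or trough. Each piece has horizontal increment $\Delta x>0$ and, by the preceding bounds, length at most $C\Delta x$. Summing over the pieces proves the lemma. ∎

## 4. Regularity under an arc–chord bound

**Proposition 7.** *For $M$-admissible waves with $K(\Gamma)\le K$,*
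$$c\le q_\pm\le C\ \text{ on }\Gamma,\qquad|\partial_s^k\theta|\le C_k\quad(k\ge1),$$
*where the positive constants depend only on $M$, $K$ and $k$.*

In this section constants depend on $M$ and $K$. We use the following theorem [14, 21]: a bi-Lipschitz embedding $\mathbb R\to\mathbb C$ extends to a bi-Lipschitz homeomorphism of $\mathbb C$, with a constant depending only on the original one.

Let $\Phi$ be such an extension of $s\mapsto z(s)$, with constant $\Lambda=\Lambda(K)$. We may assume that it takes the upper half-plane to the upper side of $\Gamma$. Put $r_1=r_0/(4\Lambda)$ and $U_r(s)=\Phi(B(s,r))$ for real $s$.

First we note that, for $0<\eta\le r_1$,
$$
u_\pm(\Phi(s\pm i\eta))\ge c(\eta)>0\qquad(s\in\mathbb R). \tag{16}
$$
To see this for $u_+$, start at $x(s)+i(y_c+r_0)$, where $u_+\ge a_+r_0$. Descend vertically to the curve $\Phi(\mathbb R+i\eta)$, and follow that curve to $\Phi(s+i\eta)$. This path has bounded length and stays at distance at least $\eta/\Lambda$ from $\partial\Omega_+$. Harnack's inequality gives (16).

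### 4.1. Hölder continuity of the velocity

**Lemma 8.** *There is $\alpha=\alpha(K)\in(0,1)$ with the following property. If $r\le r_1$ and $\zeta,\zeta'$ lie in the same closed half (upper or lower) of $B(s,r)$, then*
$$
|W(\Phi(\zeta))-W(\Phi(\zeta'))|\le C\Big(\frac{|\zeta-\zeta'|}{r}\Big)^{\alpha}\Big(\frac1{r^2}\int_{U_{4r}(s)}q^2+\gamma r\Big)^{1/2}. \tag{17}
$$
*Values on $\Gamma$ are taken from the corresponding side.*

*Proof.* For $t\le4r_1$ set
$$E_s(t)=\int_{B(s,t)}|W'\circ\Phi|^2+\gamma t,\qquad\lambda(t)=\int_{\partial U_t(s)}|W'|\,|dz| .$$
By the Cauchy–Schwarz inequality, $\lambda(t)^2\le CtE_s'(t)$.

The curve $\partial U_t(s)$ consists of one arc in each fluid, and both arcs end at $z(s+t)$. Let $\bar\theta=\theta(s+t)$. We claim that
$$q\,|\theta-\bar\theta|\le4\pi\lambda(t)\quad\text{on }\partial U_t(s).$$
At a point $p$ with $q(p)\le2\lambda$, this follows from $|\theta|<\pi$. If $q(p)>2\lambda$, then $q\ge q(p)/2$ on the whole arc containing $p$. Hence $|\theta(p)-\bar\theta|\le\int|dW|/q\le2\lambda/q(p)$. This proves the claim.

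Now take $f=\theta-\bar\theta$ in (2). Since $|dq|\le|dW|$ and $\Gamma\cap U_t(s)$ has length $2t$,
$$\int_{U_t(s)}|W'|^2\le4\pi\lambda(t)^2+4\pi\gamma t .$$
Thus $E_s\le CtE_s'$. So $t^{-2\alpha}E_s(t)$ is nondecreasing for some $\alpha=\alpha(K)\in(0,1)$.

Let $N$ be the last factor in (17). By (5), $E_s(3r)\le CN^2$. Take $\zeta=\xi+i\eta$ with $|\xi-s|\le r$ and $0<|\eta|\le r$. The disc $B(\Phi(\zeta),|\eta|/\Lambda)$ misses $\Gamma$ and lies in $U_{2|\eta|}(\xi)$. The mean value inequality gives
$$|W'(\Phi(\zeta))|^2\le\frac{C}{\eta^2}E_\xi(2|\eta|)\le\frac{C}{\eta^2}\Big(\frac{|\eta|}r\Big)^{2\alpha}E_\xi(2r)\le\frac{C}{\eta^2}\Big(\frac{|\eta|}r\Big)^{2\alpha}N^2 .$$
So $|\nabla(W\circ\Phi)|\le CNr^{-\alpha}|\eta|^{\alpha-1}$. Integrating along two vertical segments and one horizontal segment gives (17). ∎

By (14) and (17), $W\circ\Phi$ is uniformly bounded and uniformly Hölder continuous on half-discs of radius $r_1$.

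### 4.2. No double stagnation

**Lemma 9.** *We have $q_++q_-\ge c>0$ on $\Gamma$.*

*Proof.* Suppose that $q_++q_-\to0$ at points $z_n$ on a sequence of such waves. By (11) and Hölder continuity, the arclength from $z_n$ to every crest and trough is bounded below. Apply the arc–chord bound to $z_n$ and its mirror images. It shows that the distance from $z_n$ to the symmetry lines is also bounded below.

By symmetry we may assume that $z_n$ lies in the strip $S$. Translate the plane and the parameter so that $z_n=\Phi_n(0)=0$. Write $B_r=B(0,r)$, and let $B_r^\pm$ be its open halves. For a fixed $r_2\in(0,r_1]$, the set $\Phi_n(\overline{B_{r_2}})$ lies in the translate of $S$. So (6) and (8) apply there.

Along a subsequence, $\gamma_n\to\gamma\ge0$, the maps $\Phi_n$ converge locally uniformly to a bi-Lipschitz map $\Phi$, and
$$V_n^\pm:=W_n\circ\Phi_n\to V^\pm\quad\text{uniformly on }\overline{B_{r_2}^\pm},\qquad V^\pm(0)=0 .$$
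The functions $u_\pm$ also converge. Their limits vanish on the limiting interface and are harmonic in $\Phi(B^\pm_{r_2})$, with gradients of modulus $|V^\pm\circ\Phi^{-1}|$. By (16) they are positive there. Hence $V^\pm\not\equiv0$.

It follows that $\gamma>0$, since otherwise (4) would make $V^\pm$ constant. Define
$$Q(r)=\max_\pm\ \max_{\overline{B_r^\pm}}|V^\pm|,\qquad P(r)=Q(r)^2/r .$$

*Step 1: $\limsup_{r\to0}P(r)>0$.* Suppose not. The Bernoulli condition passes to the limit and gives, for real $s$,
$$2\gamma\,|\operatorname{Im}\Phi(s)|=\big||V^-(s)|^2-|V^+(s)|^2\big|=o(|s|).$$
Since $|\Phi(s)|\ge|s|/\Lambda$, the limiting interface misses a small sector with vertex $0$, opening $3\pi/4$ and bisector pointing upward. By (15), the limit of $u_+$ or of $u_-$ is at least $ct^{4/3}$ at the point $it$. But it is also at most $tQ(\Lambda t)=o(t^{3/2})$, a contradiction.

*Step 2: choice of scales.* Fix $0<\kappa<\limsup P$. There are $r_j\to0$ with $P(r_j)\ge\kappa$ and $P(8r_j)\le2P(r_j)$. Otherwise there would be $r_3\le r_2/8$ such that $P(r)\ge\kappa$ implies $P(8r)>2P(r)$ for all $r\le r_3$. Iterating from arbitrarily small $r$ would then make $P$ unbounded on $[r_3,8r_3]$. Thus
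$$
Q(r_j)^2\ge\kappa r_j,\qquad Q(8r_j)\le4Q(r_j). \tag{18}
$$

*Step 3: blow-up.* Let $\mu_n(r)$ be the minimum of $\theta_n$ on $\Phi_n(\overline{B_r})$. These functions are bounded and nonincreasing. By Helly's theorem we may assume that $\mu_n\to\mu$ pointwise. Put $\mu_0=\mu(0+)$.

For each $j$ choose $n=n(j)$ so large that $|V_n^\pm-V^\pm|\le Q(r_j)/j$, and $|\mu_n-\mu|\le1/j$ at the two radii $r_j/j$ and $2r_j$. Define
$$\tilde\Phi_j(\zeta)=\frac{\Phi_n(r_j\zeta)}{r_j},\qquad\tilde V_j^\pm(\zeta)=\frac{V_n^\pm(r_j\zeta)}{Q(r_j)},\qquad\vartheta_j(\zeta)=\theta_n(\Phi_n(r_j\zeta)).$$
By (17) with $r=2r_j$ and by (18), the functions $\tilde V_j^\pm$ are uniformly bounded and Hölder continuous on $\overline{B_2^\pm}$. Along a subsequence, $\tilde\Phi_j\to\tilde\Phi$ and $\tilde V_j^\pm\to\tilde V^\pm$ uniformly there. We have
$$\tilde V^\pm(0)=0,\qquad\max_\pm\ \max_{\overline{B_1^\pm}}|\tilde V^\pm|=1 .$$
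We may also assume that $\vartheta_j\to\vartheta$ locally uniformly in $B_2^\pm$. After composition with $\tilde\Phi^{-1}$, the functions $\tilde V^\pm$ are holomorphic and $\vartheta$ is harmonic on each side.

By (8) and the choice of $n(j)$,
$$
\min_{|\zeta|=t}\vartheta_j=\min_{|\zeta|\le t}\vartheta_j\longrightarrow\mu_0\qquad\text{for every }t\in(0,2]. \tag{19}
$$
In particular $\vartheta\ge\mu_0$.

Assume $\tilde V^-\not\equiv0$; the other case is identical. Since $\tilde V^-(0)=0$, this function is not constant, so its argument $-\vartheta$ is not constant either. The strong minimum principle gives
$$
\vartheta>\mu_0\quad\text{in }B_2^- . \tag{20}
$$

*Step 4: $\vartheta=\mu_0$ on a real set of positive measure.* A nonzero holomorphic function cannot tend to zero along a boundary arc (Radó's theorem). So $\tilde V^-$ is nonzero on an open dense subset of $(-2,2)$. Choose a nondegenerate compact interval $I\subset(0,1)$ such that $\tilde V^-\ne0$ on $J=I\cup(-I)$.

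Near $J$ the functions $\vartheta_j$ are equicontinuous. On the closed lower side this holds because they are continuous branches of $-\arg\tilde V_j^-$. On the upper side, the functions $\vartheta_j\circ\tilde\Phi_j^{-1}$ are harmonic and bounded by $\pi$, and they share these equicontinuous boundary values. Beurling's estimate for harmonic measure in simply connected domains then gives equicontinuity up to the boundary.

Hence $\vartheta_j\to\vartheta$ uniformly on the annulus $\{|\zeta|\in I\}$, where $\vartheta$ extends continuously. By (19), $\vartheta$ attains the value $\mu_0$ on each circle $|\zeta|=t$ with $t\in I$. By (20), this does not happen in $B_2^-$. If it happens in $B_2^+$, then $\vartheta\equiv\mu_0$ in $B_2^+$, and so on $J$. In every case $\vartheta(t)=\mu_0$ or $\vartheta(-t)=\mu_0$. Thus $\vartheta=\mu_0$ on a subset of $J$ of positive measure.

*Step 5: contradiction.* Put
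$$v_j=\vartheta_j-\min_{\overline{B_2}}\vartheta_j+1/j .$$
Apply (6) with a cutoff that corresponds to one supported in $B_2$ and equal to $1$ on $B_1$. After dividing by $Q(r_j)^2$, we get
$$\int_{B_1^-}|\tilde V_j^-|^2\,|\nabla\log v_j|^2\le C .$$
For small $\varepsilon$, the weights are bounded below on the two rectangles $J\times(-\varepsilon,0)$. By (19) and (20), $\log v_j$ is bounded on compact subsets of these rectangles. By Poincaré's inequality, $\log v_j$ is therefore bounded in $H^1$ of the rectangles, and its trace is bounded in $L^2(J)$.

But by Step 4, $\log v_j\to-\infty$ on a subset of $J$ of positive measure. This contradicts Fatou's lemma. ∎

### 4.3. Proof of Proposition 7

By Lemmas 8 and 9, near each point of $\Gamma$ one of the two traces of $W$ is Hölder continuous and bounded away from zero. So $\theta$ is uniformly $C^\alpha$ in arclength. With the arc–chord bound, this makes $\Gamma$ a uniformly $C^{1,\alpha}$ graph, after rotation, in discs of a fixed radius. The Hopf lemma in $C^{1,\alpha}$ domains and (16) now give $q_\pm\ge c$. The upper bound on $q_\pm$ was noted after Lemma 8.

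In such rotated coordinates $(X,Y)$, take $p=\psi$ as an independent variable and write $Y=Y(X,p)$. This function is continuous, uniformly $C^{1,\alpha}$ on each side of $p=0$, and satisfies $c\le Y_p\le C$. Problem (1) becomes the weak height equation
$$
\partial_X\Big(\frac{Y_X}{Y_p}\Big)-\partial_p\Big(\frac{1+Y_X^2}{2Y_p^2}+\frac12\,\hat b(X)\mathbf 1_{p>0}\Big)=0 , \tag{21}
$$
as in [6]. Here $\hat b(X)$, the value of $b$ on $\Gamma$, is affine in $(X,Y(X,0))$ with bounded coefficients.

The equation is uniformly elliptic, because $(1+Y_X^2)/(2Y_p)$ has positive definite Hessian for $Y_p>0$. Difference quotients of $Y$ in $X$ solve linear divergence-form equations with piecewise $C^\alpha$ coefficients and data. The Schauder estimate for a flat interface [11] bounds them in $C^{1,\alpha}$ on each side. The equation then bounds $Y_{pp}$ in $C^\alpha$ on each side. Iterating bounds all derivatives. ∎

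## 5. Periodic waves

### 5.1. Formulation

Let $\mathcal X$ be the space of odd $2\pi$-periodic $C^{1,1/2}$ functions. Let $\mathcal Y$ be the space of even ones, modulo constants. For $\theta\in\mathcal X$ with $\int_0^{2\pi}\cos\theta>0$, put
$$z_\theta(t)=iy_0+\lambda\int_0^te^{i\theta},\qquad\lambda=\frac{2L}{\int_0^{2\pi}\cos\theta},$$
where $y_0$ is fixed by $\int y\,dx=0$. Let $\mathcal O$ be the open set of such $\theta$ for which $z_\theta$ is injective and lies in the open channel.

For $\theta\in\mathcal O$, solve the first two lines of (1), and set
$$\mathcal F(\theta,\gamma)=(q_-^2-q_+^2+2\gamma y)\circ z_\theta\in\mathcal Y .$$
Locally the layers can be pulled back to fixed domains by $C^{2,1/2}$ diffeomorphisms depending smoothly on $\theta$. So $\mathcal F$ is smooth, by Schauder theory. At a zero of $\mathcal F$ the curve is $C^\infty$, by the bootstrap for (21). Thus the zeros are the symmetric waves. Also $\mathcal F(0,\gamma)=0$.

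**Lemma 10.** *At every zero, $D_\theta\mathcal F$ is Fredholm of index zero. Moreover,*
$$D_\theta\mathcal F(0,\gamma)\sin nt=\frac{2(\gamma_n-\gamma)}{k_n}\cos nt .$$

*Proof.* A variation $\dot\theta$ displaces the curve by $(T+iN)e^{i\theta}$, where $T,N\in C^{2,1/2}$ are real and $N_t+\theta_tT=\lambda\dot\theta$. The Eulerian variation of $\psi$ is harmonic, equals $-q_\pm N$ on $\Gamma$, and vanishes on the walls. In an infinite layer it is bounded.

Let $\mathcal G_\pm$ be the Dirichlet–Neumann operators of the layers, with outward normals. Then
$$D_\theta\mathcal F\,\dot\theta=-2q_-\mathcal G_-(q_-N)-2q_+\mathcal G_+(q_+N)+(\text{smooth multiples of }N\text{ and }T).$$
Each $\mathcal G_\pm$ equals $\lambda^{-1}\mathcal H\partial_t$ up to an operator of order zero, where $\mathcal H$ is the periodic Hilbert transform. So $D_\theta\mathcal F$ is a compact perturbation of
$$\dot\theta\mapsto-2(q_-^2+q_+^2)\,\mathcal H\dot\theta .$$
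This map is an isomorphism $\mathcal X\to\mathcal Y$. Indeed, $\mathcal H$ maps $\mathcal X$ isomorphically onto the even functions of mean zero. Multiplication by a smooth positive even function maps these isomorphically onto $\mathcal Y$.

At $\theta=0$ the lower-order term is $2\gamma N$. For $\dot\theta=\sin nt$ we have $N=-k_n^{-1}\cos nt$, on which $\mathcal G_\pm$ acts as $k_n\coth k_nh_\pm$. This gives the formula. ∎

Define the open set
$$\mathcal N=\{\theta\in\mathcal X:\ 0<\theta<\pi\text{ on }(-\pi,0),\ \ \theta'(-\pi)>0>\theta'(0)\}.$$
The use of Hopf's lemma to prevent $|\theta|=\pi$ in the next proof follows Maklakov and Sharipov [15].

**Lemma 11.** *If $\mathcal F(\theta,\gamma)=0$, $\theta\not\equiv0$ and $0\le\theta\le\pi$ on $[-\pi,0]$, then $\theta\in\mathcal N$.*

*Proof.* The strong maximum principle gives $0<\theta<\pi$ in $S\cap\Omega_\pm$. Suppose $\theta\in\{0,\pi\}$ at a point of $\Gamma\cap S$. By Hopf's lemma, $\partial_\nu\theta_-$ and $\partial_\nu\theta_+$ are nonzero there and have opposite signs. This contradicts (3).

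Suppose $\theta'(0)=0$. Since $\theta$ vanishes on $x=0$, we have $\nabla\theta=0$ and $\theta_{xx}=\theta_{yy}=0$ at the crest, from both sides. Serrin's corner lemma [18] in the two right-angled corners of $S\cap\Omega_\pm$ gives $(\theta_-)_{xy}>0>(\theta_+)_{xy}$. But differentiating (3) along $\Gamma$ at the crest gives $q_-^2(\theta_-)_{xy}=q_+^2(\theta_+)_{xy}$. So $\theta'(0)<0$. The trough is treated in the same way. ∎

### 5.2. The global branch

By Lemma 10, at each $\gamma_n$ the kernel is one-dimensional and the Crandall–Rabinowitz transversality condition holds. So the nontrivial zeros near $(0,\gamma_n)$ form a curve on which $\theta=\varepsilon\sin nt+o(\varepsilon)$. There are no other bifurcation points on the trivial line.

We use the global theorem for Fredholm maps [19, Theorem 4.3]. It applies to a smooth map on a connected open set on which $D_\theta\mathcal F$ is Fredholm of index zero. Let $\mathcal K$ be the component, through a Crandall–Rabinowitz point, of the relative closure of the nontrivial zeros. The theorem says that $\mathcal K$ is noncompact or contains a second trivial point.

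We apply it at $(0,\gamma_1)$. As the domain we take the component containing the trivial line of the open subset of $\mathcal O\times\mathbb R$ where the Fredholm property holds. By Lemma 10, this domain contains every connected set of zeros through $(0,\gamma_1)$.

Consider the points of $\mathcal K$ with $\theta\in\pm\mathcal N$, together with $(0,\gamma_1)$. They form an open subset of $\mathcal K$, by the local description at $\gamma_1$. They also form a closed subset, by Lemma 11 and because $\sin nt$ changes sign on $(-\pi,0)$ for $n\ge2$. So they make up all of $\mathcal K$. Hence $\mathcal K$ has no second trivial point and is noncompact.

Let $\mathcal C$ be the part of $\mathcal K$ where $\theta\in\mathcal N\cup\{0\}$. The shift $\theta\mapsto\theta(\cdot+\pi)$ exchanges it with the part where $-\theta\in\mathcal N\cup\{0\}$. These two parts are closed, cover $\mathcal K$, and meet in a single point. Therefore
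$$
\mathcal C\text{ is connected, noncompact, and closed in }\mathcal O\times\mathbb R. \tag{22}
$$

**Proof of Theorem 1.** The nontrivial elements of $\mathcal C$ are regular waves. By Lemma 4(b) they are all $M$-admissible for one $M$. By (4) and Lemma 5, they have $0<\gamma\le C$ and stay away from the walls.

On $\{K(\Gamma)\le K\}$ we have $L/\pi\le\lambda\le KL/\pi$, and Proposition 7 bounds $\theta$ in $C^2$. So this subset is precompact in $\mathcal X\times\mathbb R$. The bounds on $\lambda$, on $K(\Gamma)$ and on the distance to the walls pass to limits, which therefore lie in $\mathcal O\times\mathbb R$. Hence the subset is compact. By (22), $K(\Gamma)$ is unbounded on $\mathcal C$.

Assertion 2 now follows from Lemma 6. Finally, $\Theta$ is continuous on the connected set $\mathcal C$, vanishes at the flat solution, and exceeds $\pi/2+\delta$ somewhere. ∎

## 6. Solitary waves and bores

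### 6.1. Long-wave limits

Consider a sequence of $M$-admissible waves with $L\to\infty$ and $\Theta\le\pi/2+\delta$, where $\delta=\delta(M)$ comes from Lemma 6. Pass to a subsequence along which $a_\pm,h_\pm,\gamma,b_0,y_t,y_c$ converge. We denote the limits by the same letters and define $G$ with them. Then (12) still holds.

By Lemma 6, Proposition 7 and (10), any sequence of horizontal translates has a subsequence that converges smoothly on compact sets to a solution of (1) satisfying (10). Call such solutions *limit flows*. By a diagonal argument, limits of translates of a limit flow are again limit flows.

Let $\mathcal L\subset[y_t,y_c]$ be the set of $d$ for which the line $y=d$ is the interface of a limit flow. By Phragmén–Lindelöf, that flow is $\psi=\sigma_\pm(d)(y-d)$.

**Lemma 12.**

*(a) The height along the interface of a limit flow is monotone, unless a crest or a trough stays at bounded distance. In that case the interface is symmetric about this point and monotone on each side. At both ends, every limit flow tends to a flat flow with level in $\mathcal L$.*

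*(b) If $d\in\mathcal L$, then $G(d)=0$ and $G'(d)\le0$.*

*(c) $\mathcal L$ contains a point $d\le0$ and a point $d\ge0$.*

*Proof.* (a) Since $L\to\infty$, at most one crest or trough stays at bounded distance. So the height is bounded and eventually monotone at each end, and it has limits there. Translates toward either end converge to the corresponding flat flow.

(b) The Bernoulli condition gives $G(d)=0$. At most one symmetry line survives in the limit, and the flat flow is invariant under horizontal translation. So (7) holds for it with every Lipschitz $\phi$ compactly supported in the channel.

Take $\phi=\phi_1(\varepsilon x)\phi_2(y)$ with $\phi_2(d)=1$, let $\varepsilon\to0$, and take the infimum over $\phi_2$. This gives
$$\gamma\le\frac{\sigma_-(d)^2}{h_-+d}+\frac{\sigma_+(d)^2}{h_+-d},$$
which is the inequality $G'(d)\le0$.

(c) For the $n$th wave put $Y_n(\xi)=y(\xi\ell_n)$, $-1\le\xi\le0$. These functions are monotone and bounded, so a subsequence converges pointwise to some $Y$. At each interior continuity point $\xi$ of $Y$, the translates centered at $z(\xi\ell_n)$ converge to a flat flow. So $Y\in\mathcal L$ almost everywhere.

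On $[0,2\pi/3]$ we have $1-\cos\theta\le\sqrt3\sin\theta$. Since $\int y\cos\theta\,ds=0$ over a half-period,
$$\Big|\int_{-1}^0Y_n\,d\xi\Big|=\frac1{\ell_n}\Big|\int_{-\ell_n}^0y\,(1-\cos\theta)\,ds\Big|\le\frac{\sqrt3M^2}{\ell_n}\to0 .$$
Hence $\int Y=0$, which proves (c). ∎

We will also use the formula
$$
G''(d)=\frac{6a_-^2h_-^2}{(h_-+d)^4}-\frac{6a_+^2h_+^2}{(h_+-d)^4}, \tag{23}
$$
in which the term for an infinite layer is absent.

### 6.2. Proof of Theorem 2

Let $R=4(1+C_*)^2$, with $C_*$ from Lemma 4(c). By that lemma, all regular waves with $L\ge1$ have $A\le C_*h_-$. So they are $M$-admissible with $M$ independent of $L$. Let $\delta=\delta(M)$. For each such $L$, the proof of Theorem 1 gives a regular wave with $\Theta=\Theta_0$. Let $L\to\infty$.

For $-h_-<d\le C_*h_-$ and finite $h_+\ge Rh_-$,
$$\frac{a_+h_+}{(h_+-d)^2}\le\frac{4a_+}{h_+}<\frac{a_-}{(1+C_*)^2h_-}\le\frac{a_-h_-}{(h_-+d)^2}.$$
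So $G$ is strictly convex on this interval, by (23). The same is clear if $h_+=\infty$.

A strictly convex function has at most one zero at which its derivative is nonpositive. By Lemma 12(b) and (c), $\mathcal L=\{0\}$. It follows that $G>0$ on $(-h_-,0)$, so (12) forces $y_t=0$.

Center the waves at points where $\theta=\Theta_0$. The limit flow has $\Theta=\Theta_0$. Its interface lies in $y\ge0$ and tends to $y=0$ at both ends. By Lemma 12(a), it is symmetric about a crest and monotone on each side.

The same lemma gives $\nabla\psi\to(0,a_\pm)$ as $|x|\to\infty$ with $y$ bounded. If $h_+=\infty$, then $\psi-a_+y$ is bounded and harmonic, so its gradient is $O(1/y)$ uniformly in $x$. Finally $\gamma>0$, since otherwise (4) would make the limit flow flat. ∎

### 6.3. Proof of Theorem 3

We let the parameters vary along the periodic branch in a way that forces the long-wave limit to be a bore with the right density ratio.

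Let $D$ be as in the theorem, and put $\tau=2D-H\in(0,D)$. Set
$$\varepsilon=\min\big(D/2,\ c_0\,\tau^{3/2}H^{-1/2}\big),$$
where $c_0$ is an absolute constant determined in Step 4.

*Step 1: periodic waves.* Let $L$ be large. In Section 5, replace the fixed parameters by
$$h_-=D-\hat y,\qquad h_+=H-h_-,\qquad a_\pm=h_\pm,$$
where, with $y=\operatorname{Im}z_\theta$,
$$\hat y=\frac{y(0)+y(\pi)}2+\frac12\sqrt{(y(0)-y(\pi))^2+L^{-2}} .$$
Add the condition $0<h_-<H$ to the definition of $\mathcal O$.

The function $\hat y$ is smooth in $\theta$ and invariant under the shift by $\pi$. This dependence changes $D_\theta\mathcal F$ by an operator of finite rank. That operator vanishes at $\theta=0$, because a change of parameters alters $q_-^2-q_+^2$ only by a constant there. So Lemmas 10 and 11 and the proof of (22) are unchanged.

For a regular wave, $0<y_c\le\hat y\le y_c+1/(2L)$. Hence the regular waves in $\mathcal C$ with $h_-\ge\varepsilon$ are $M$-admissible, with $M$ depending only on $D$ and $H$. Let $\delta=\delta(M)$ and $0<\Theta_0\le\pi/2+\delta$.

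As in the proof of Theorem 1, the subset $\{\Theta\le\Theta_0,\ h_-\ge\varepsilon\}$ of $\mathcal C$ is compact. It contains the flat solution, at which both inequalities are strict. By (22) it is not open in $\mathcal C$. So it contains a regular wave with
$$\text{(i) }\ \Theta=\Theta_0\qquad\text{or}\qquad\text{(ii) }\ h_-=\varepsilon .$$

Let $L\to\infty$ along a sequence on which the same alternative holds. In the limit, $h_-+y_c=D$. Also $y_t<y_c$: in case (i) this follows from the curvature bound, and in case (ii) from $y_c=D-\varepsilon>0$.

*Step 2: the limit is a bore.* Since $a_\pm=h_\pm$, formula (23) shows that $G''$ is strictly decreasing and $G''(0)=0$. By (12), $G$ is not strictly decreasing. Hence $G'>0$ exactly on an interval $(e_1,e_2)$ containing $0$, and $G$ is strictly decreasing on each side of this interval.

By Lemma 12(b) and (c), $\mathcal L=\{d_1,d_2\}$ with $d_1\le e_1<0<e_2\le d_2$. We have $G>0$ to the left of $d_1$ and $G<0$ to the right of $d_2$. So (12) gives $y_t=d_1$ and $y_c=d_2$.

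Center the waves on a rising arc: at a point where $\theta=\Theta_0$ in case (i), and at a point where $y=0$ in case (ii). The limit flow is not flat; in case (ii) this is because $0\notin\mathcal L$.

Suppose its interface attained the height $d_2$. Hopf's lemma applied to (10) would give $q_+>\sigma_+(d_2)$ and $q_-\le\sigma_-(d_2)$ at that point. Then $G(d_2)>0$, which is false. Likewise $d_1$ is not attained. By Lemma 12(a), the interface rises monotonically from $d_1$ to $d_2$.

*Step 3: the end states.* This is the classical conjugate flow computation. Let $m_\pm=a_\pm h_\pm$. The end levels lie at heights $D_1=h_-+d_1$ and $D$ above the bed.

Apply Cauchy's theorem to $W^2dz$ in each fluid between two distant vertical sections, take imaginary parts, and add. Since $\operatorname{Im}(W^2dz)=-q^2dy$ on $\Gamma$, we obtain $F(D_1)=F(D)$, where
$$F(Y)=\frac{m_-^2}{Y}+\frac{m_+^2}{H-Y}+\int_0^Yb(t-h_-)\,dt .$$
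Also $F'(Y)=-G(Y-h_-)$ vanishes at $D_1$ and $D$. The polynomial $Y(H-Y)(F(Y)-F(D))$ has degree at most four, and its $Y^4$ coefficient is $\gamma$. Therefore
$$Y(H-Y)\big(F(Y)-F(D)\big)=\gamma\,(Y-D_1)^2(Y-D)^2 .$$
Evaluating at $Y=0$ and $Y=H$ gives
$$
\sigma_-(d_1)^2=\frac{m_-^2}{D_1^2}=\frac{\gamma D^2}{H},\qquad\sigma_+(d_1)^2=\frac{m_+^2}{(H-D_1)^2}=\frac{\gamma(H-D)^2}{H}. \tag{24}
$$
In particular $\gamma>0$ and $b(d_1)=\gamma\tau$.

*Step 4: case (ii) is impossible.* Suppose $D_1\le D/2$. Then $[d_1,d_1+\tau/4]\subset[d_1,d_2]$, and $q_-^2\ge b\ge\gamma\tau/2$ on $\Gamma$ at these heights. By (24), $u_-\le m_-\le\sqrt{\gamma H}\,D_1$. Apply (9) at height $d_1+\tau/8$ with $r=\tau/16$:
$$\sqrt{\gamma\tau/2}\le C\sqrt{\gamma H}\,D_1/\tau .$$
So $D_1\ge c_0\tau^{3/2}H^{-1/2}$ with an absolute constant $c_0>0$. This is the constant used to define $\varepsilon$.

Thus $D_1\ge\varepsilon$ in all cases. Since $d_1<0$, we get $h_->D_1\ge\varepsilon$. So case (i) holds, and the bore has $\Theta=\Theta_0$.

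Finally, (24) gives
$$\frac{\sigma_-(d_1)}{\sigma_+(d_1)}=\frac{D}{H-D}=\sqrt{\frac{\rho_-}{\rho_+}} .$$
Move the origin of $y$ to the level $d_1$, and multiply $\psi$ by a constant so that the upstream speeds are $\sqrt{\rho_\pm}$. The result solves (1) with $a_\pm=\sqrt{\rho_\pm}$ and depths $D_1$ and $H-D_1$, and it has all the stated properties. ∎
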